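\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\g}{\mathsf g}
\newcommand{\En}{\mathsf E}
\newcommand{\I}{\mathcal I}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\vt}{\vartheta}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\title[Uniform LSI for super-Coulombic Riesz gases]{Uniform logarithmic Sobolev inequalities and generation of chaos for super-Coulombic Riesz gases}
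\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a logarithmic Sobolev inequality with a constant independent of the number of particles for the mean-field Riesz gas on $\T^d$. It holds for every $d\ge2$, every positive exponent $d-2\le s<d$, every temperature and every Lipschitz external potential. This gives the uniform modulated inequality of Rosenzweig and Serfaty in this range, and hence unconditional generation of chaos. For $s>d-2$ a particle can be caged by the others, so no uniform one-particle inequality exists. We show instead that cages are mechanically unstable. The proof combines an Earnshaw-type theorem valid for all $s<d$ with a regularity theory for nearly stationary configurations.
\end{abstract}
\maketitle

\section{Introduction}

Let $0<s<d$ and let $\g$ be the zero-mean periodic Riesz potential on $\T^d$. Its Fourier coefficients are proportional to $|k|^{s-d}$, and $\g-\frac1s|x|^{-s}$ is smooth near the origin. For $X_N=(x_1,\dots,x_N)$ and $\beta>0$, consider
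\begin{equation}\label{gibbs}
d\P^V_{N,\beta}=\frac{e^{-\beta\mathcal H_N}}{Z^V_{N,\beta}}\,dX_N,\qquad
\mathcal H_N=\frac1N\sum_{i<j}\g(x_i-x_j)+\sum_iV(x_i).
\end{equation}
This measure is reversible for the Langevin dynamics
\begin{equation}\label{sde}
dx_i^t=-\nabla_i\mathcal H_N(X_N^t)\,dt+\sqrt{2/\beta}\,dW_i^t .
\end{equation}
The dynamics relaxes in entropy at a rate independent of $N$ if \eqref{gibbs} satisfies a \emph{uniform logarithmic Sobolev inequality} (LSI):
\begin{equation}\label{LSI}
\Ent_{\P^V_{N,\beta}}(f^2)\le C_{LS}\int|\nabla f|^2\,d\P^V_{N,\beta}\qquad\text{for all }N\ge1,\ f\in C^1((\T^d)^N).
\end{equation}
Rosenzweig and Serfaty \cite{RS} single out the uniform LSI for Riesz gases in dimension $d\ge2$ as an open problem. We solve it on the torus, at all temperatures, for the Coulomb gas in dimension $d\ge3$ and for the whole super-Coulombic range.

\subsection{Modulated Gibbs measures and modulated free energy}
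Let $\mu_N=\frac1N\sum_i\delta_{x_i}$. The modulated energy \cite{Du,Se} and the modulated Gibbs measure relative to a density $\mu$ are
\[
F_N(X_N,\mu)=\frac12\iint_{x\ne y}\g(x-y)\,d(\mu_N-\mu)^{\otimes2},\qquad
\mathbb Q_{N,\beta}(\mu)=\frac{e^{-\beta NF_N(\cdot,\mu)}\mu^{\otimes N}}{K_{N,\beta}(\mu)} .
\]
Expanding $F_N$ shows that
\begin{equation}\label{QP}
\mathbb Q_{N,\beta}(\mu)=\P^V_{N,\beta}\quad\text{with}\quad V=-\g*\mu-\beta^{-1}\log\mu .
\end{equation}
Write $H_N$ for relative entropy divided by $N$. The modulated free energy \cite{BJW} of a law $f_N$ is
\[
E_N(f_N,\mu)=\beta^{-1}H_N(f_N|\mu^{\otimes N})+\E_{f_N}F_N(X_N,\mu).
\]
The main theorem of \cite{RS} is conditional. If the measures $\mathbb Q_{N,\beta}(\mu^t)$ satisfy a uniform LSI along the mean-field flow, then $E_N$ decays exponentially down to an error $o_N(1)$, whether or not the initial law is chaotic. This is called \emph{generation of chaos}. The hypothesis is checked in \cite{RS} in dimension one, by the convexity argument of \cite{CL}.

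\subsection{Uniform inequalities for singular interactions}
For regular interactions, uniform LSIs are known at weak coupling \cite{GLWZ}, for flat-convex energies \cite{Wa,CNZ}, and under conditions on the free energy \cite{BBD}. For singular interactions in dimension $d\ge2$, the closest results are the following.
\begin{itemize}
\item Rosenzweig \cite{Ro} proves a uniform LSI for the planar logarithmic gas with quadratic confinement, at every temperature.
\item Becker and Menegaki \cite{BM} prove a uniform Poincar\'e inequality for weakly coupled Coulomb gases in $\R^d$, $d\ge3$.
\item Guillin, Liu, Nectoux and Wu \cite{GLNW} prove a uniform LSI at weak coupling for the Coulomb gas on $\T^2$ and $\T^3$, and for $0<s\le1$ on $\T^3$.
\end{itemize}
Uniform spectral gaps for symmetric observables of the Ginibre ensemble, which lies in a different temperature regime, are obtained in \cite{Ch,Su}. All these works have $s\le d-2$.

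The proofs in \cite{BM,GLNW} start from an inequality for one particle that is uniform in the positions of the others. They obtain it from the sign of $\Delta\g$. For $s>d-2$ such an inequality is false at every temperature. Indeed, spread the other particles over a sphere of radius $\varepsilon$. Since $|x|^{-s}$ is strictly subharmonic away from the origin, they create a well of depth of order $\varepsilon^{-s}$ around the center. A proof must therefore use the collective motion of the particles that form such a \emph{cage}. There is a second obstacle: the LSI in \cite{GLNW} uses the boundedness of $K_{N,\beta}$ \cite{WZ}, which requires $s<d/2$.

\subsection{Main result}

\begin{thm}\label{main}
Let $d\ge2$, $d-2\le s<d$, $s>0$, $\beta>0$ and $A\ge0$. There is a constant $C_{LS}=C_{LS}(d,s,\beta,A)$ such that \eqref{LSI} holds for every $V$ with $\|\nabla V\|_{L^\infty}\le A$.

Consequently, the modulated Gibbs measures $\mathbb Q_{N,\beta}(\mu)$ satisfy a uniform LSI whose constant depends only on $d,s,\beta$ and $\|\nabla\log\mu\|_{L^\infty}$.
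\end{thm}

There is no smallness or convexity assumption, and $f$ need not be symmetric.

\begin{remark}
The restriction $d\ge2$ is necessary, because labelled particles on the circle cannot cross. We do not treat confinement in $\R^d$, the logarithmic case, or $s<d-2$. We make no attempt to track the dependence of $C_{LS}$ on $\beta$.
\end{remark}

\subsection{Applications}
By the standard consequences of an LSI \cite[Chapter 5]{BGL}, the dynamics \eqref{sde} has a spectral gap and contracts relative entropy at rates independent of $N$. The measure \eqref{gibbs} also has dimension-free Gaussian concentration. In addition, the conclusion of \cite{RS} becomes unconditional.

\begin{cor}\label{chaos}
Let $d,s,\beta$ be as in Theorem \ref{main} and let $V=0$. Let $\mu^t$ solve
\[
\partial_t\mu=\dv(\mu\nabla\g*\mu)+\beta^{-1}\Delta\mu
\]
with a smooth positive probability density $\mu^0$ as initial datum. Let $f_N^t$ evolve under the reversible semigroup of \eqref{sde}, from any density with $E_N(f_N^0,\mu^0)<\infty$. There are $c,C>0$, depending only on $d,s,\beta,\mu^0$, such that for all $N$ and $t\ge0$,
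\[
H_N\big(f_N^t\,|\,(\mu^t)^{\otimes N}\big)+|E_N(f_N^t,\mu^t)|\le Ce^{-ct}|E_N(f_N^0,\mu^0)|+CN^{\frac sd-1}.
\]
\end{cor}

The same bound without the factor $e^{-ct}$ is the uniform-in-time propagation of chaos proved in \cite{CRS}.

\subsection{Comments on the proof}
We bound the entropy by the sum of the one-particle conditional entropies. We then show that the configurations in which these are not controlled by one-particle gradients carry a large Fisher information. Three mechanisms are involved.

First, Earnshaw's theorem on the instability of electrostatic equilibria has a many-particle version for all $s<d$. A suitable superposition of small incompressible vortices lowers the short-range energy at second order. The sign computation is the one behind the dissipation of negative Sobolev norms in the Kraichnan model \cite{GGM}. We use it to show that the energy of isolated close pairs is negligible.

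Second, the remaining energy obeys a monotonicity formula of the kind known for stationary harmonic maps and Yang--Mills fields \cite{Pr}. It comes from the stress-energy tensor of the Caffarelli--Silvestre extension \cite{CS,Du,Se}. It is exactly critical for bounding the potential.

Third, thermal pressure lets us pass this critical threshold. We use convex test functions, as in Serre's compensated integrability \cite{Sr}, followed by a hole-filling iteration.

The outcome is a defective LSI. As in \cite{Wa,GLNW}, the defect is removed by Rothaus' lemma.

\subsection{Organization of the paper}
Section \ref{s:proof} deduces the results from two propositions. Section \ref{s:bal} shows that Fisher information pays for all failures of local stationarity and stability. Section \ref{s:reg} contains the deterministic regularity theory, and Section \ref{s:one} the one-particle estimates. The factorization of entropy is proved in the appendix.

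\section{Proof of the main theorem}\label{s:proof}

Write $\P=\P^V_{N,\beta}$, $\E$ for its expectation, and $\I(f)=\E|\nabla f|^2$. Let $\Ent_i$ be the entropy under the law of $x_i$ given the other particles. Constants in $\lesssim$ and $\asymp$ depend on $d,s,\beta,A$. We use the torus distance and set
\[
x_{ij}=x_i-x_j,\qquad \En=1+N^{-2}\sum_{i\ne j}|x_{ij}|^{-s}.
\]
Fix a radial function $\g_0\ge0$, smooth off the origin, supported in $B(0,\frac14)$ and equal to $\frac1s|x|^{-s}$ on $B(0,\frac18)$. Then
\[
H:=\beta\mathcal H_N=H^0+H^1,\qquad H^0=\frac\beta N\sum_{i<j}\g_0(x_{ij}),\qquad|\nabla_iH^1|\lesssim1 .
\]
The density $e^{-H}$ vanishes faster than any power at collisions, so integration by parts produces no boundary terms. Fix a smooth nonincreasing function $\psi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

In the next two statements, $f$ is smooth and positive and $N\ge N_0(d,s,\beta,A)$.

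\begin{prop}\label{AT}
$\Ent_\P(f^2)\lesssim\sum_i\E\Ent_i(f^2)$.
\end{prop}

\begin{prop}\label{comp}
$\sum_i\E\Ent_i(f^2)\lesssim\I(f)+N^{-1}\E f^2$.
\end{prop}

We also need the effect of pushing particles away from a given one.

\begin{lemma}\label{push}
Fix $i$ and $0\le\rho_1<\rho_2\le\frac1{32}$. Let $\mathbf v$ have components $\mathbf v_i=0$ and $\mathbf v_j=\psi(|x_{ji}|/\rho_2)\,x_{ji}/(\rho_1+|x_{ji}|)$ for $j\neq i$. Put
\[
\Sigma=\sum_{j\ne i,\ |x_{ij}|\le\rho_2}\Big(1+\frac1N\sum_{k\ne i,j}|x_{jk}|^{-s}\min\Big(1,\frac{\rho_2}{|x_{jk}|}\Big)\Big).
\]
With sums over $j\ne i$ such that $|x_{ij}|\le\rho_2/2$,
\[
\dv\mathbf v\ge\sum_j\frac1{\rho_1+|x_{ij}|}-\frac{C\Sigma}{\rho_2},\qquad
-\mathbf v\cdot\nabla H\ge\frac\beta N\sum_j\frac{|x_{ij}|^{-s}}{\rho_1+|x_{ij}|}-\frac{C\Sigma}{\rho_2}.
\]
Moreover,
\begin{equation}\label{crude}
\E[f^2\En^{1+1/s}]\lesssim N\I(f)+N^{s+1}\E f^2 .
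\end{equation}
\end{lemma}

\begin{proof}
The map $\xi\mapsto\xi/(\rho_1+|\xi|)$ is the gradient of a convex function, and its divergence is at least $(d-1)/(\rho_1+|\xi|)$. So pairs $j,k\neq i$ inside $B(x_i,\rho_2/2)$ contribute nonnegatively to $-\mathbf v\cdot\nabla H^0$. All other pairs $j,k\ne i$ satisfy $|\mathbf v_j-\mathbf v_k|\lesssim\min(1,|x_{jk}|/\rho_2)$. The pairs $(i,j)$ give the main term.

For \eqref{crude}, take $\rho_1=0$ and $\rho_2=\frac1{32}$, so that $\Sigma\lesssim N\En$. We have
\[
\E[f^2(\dv\mathbf v-\mathbf v\cdot\nabla H)]=-2\E[f\,\mathbf v\cdot\nabla f]\le\E f^2+N\I(f).
\]
Average over $i$ and use Jensen's inequality in the form $(\En-1)^{1+1/s}\le N^{-2}\sum_{i\ne j}|x_{ij}|^{-s-1}$. This gives $\E[f^2\En^{1+1/s}]\lesssim N\E[f^2\En]+N\I(f)$. Young's inequality concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $N\ge N_0$, the two propositions and approximation give
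\[
\Ent_\P(f^2)\le C\I(f)+CN^{-1}\E f^2
\]
for all Lipschitz $f$. If $\P(f\ne0)\le\frac12$, then $\Ent_\P(f^2)\ge\log2\,\E f^2$. Apply this to the positive and negative parts of $f$ minus a median. After increasing $N_0$, we get $\Var f\lesssim\I(f)$. Rothaus' lemma \cite[Lemma 5.1.4]{BGL} states that
\begin{equation}\label{roth}
\Ent(f^2)\le\Ent((f-\E f)^2)+2\Var f,
\end{equation}
and \eqref{LSI} follows.

It remains to treat each fixed $N\geq2$, since $N=1$ is classical. By bounded perturbation we may take $V=0$. Let $\mathsf r=\min_{i\ne j}|x_{ij}|$. Lemma \ref{push} gives $|\nabla H|\ge c_N\mathsf r^{-s-1}-C_N$, while $|\Delta H|\le C_N\mathsf r^{-s-2}$. For $\phi=f\sqrt{d\P/dX_N}$ we deduce
\[
\I(f)=\int|\nabla\phi|^2+\big(\tfrac14|\nabla H|^2-\tfrac12\Delta H\big)\phi^2\ge\int|\nabla\phi|^2+(|H|-C_N)\phi^2 .
\]
The LSI of the flat torus now gives a defective LSI for $\P$. Rellich's theorem and the connectedness of the collision-free set give a Poincar\'e inequality. We conclude by \eqref{roth}. The statement on $\mathbb Q_{N,\beta}(\mu)$ follows from \eqref{QP}.
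\end{proof}

\begin{proof}[Proof of Corollary \ref{chaos}]
We follow \cite{RS}. Put $u^t=\beta^{-1}\nabla\log\mu^t+\nabla\g*\mu^t$. By \cite[Theorem 1.1]{CRS}, $\mu^t$ is smooth, is bounded above and below uniformly in $t$, and has exponentially decaying derivatives. Hence $\sup_t\|\nabla\log\mu^t\|_\infty<\infty$ and $\int_0^\infty\|\nabla u^t\|_\infty dt<\infty$.

We use the periodic form of the sharp commutator estimate \cite{CRS,RS2}. For a suitable $\mathsf C$ depending on $\sup_t\|\mu^t\|_\infty$, it states that $F_N+\mathsf CN^{s/d-1}\ge0$ and
\[
|\mathcal R^t|\le C\|\nabla u^t\|_\infty(F_N+\mathsf CN^{s/d-1}),\qquad
\mathcal R^t:=\iint_{x\ne y}(u^t(x)-u^t(y))\cdot\nabla\g(x-y)\,d(\mu_N-\mu^t)^{\otimes2}.
\]
The quantity $\beta E_N(f_N^t,\mu^t)$ differs from $H_N(f_N^t|\P)$ by the expectation of a smooth function. So the computation of \cite{BJW} is justified for the semigroup and gives, in integrated form,
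\[
\frac d{dt}E_N\le-\frac1{\beta^2N}\int\Big|\nabla\log\frac{f_N^t}{\mathbb Q_{N,\beta}(\mu^t)}\Big|^2df_N^t-\frac12\E_{f_N^t}\mathcal R^t .
\]
Jensen's inequality gives $\log K_{N,\beta}(\mu)\ge\frac\beta2\iint\g\,d\mu^{\otimes2}\ge0$, and therefore $H_N(f_N|\mathbb Q_{N,\beta}(\mu))\ge\beta E_N$. Let $c=4/(\beta C_{LS})$. By Theorem \ref{main}, the function $\mathcal E=E_N+\mathsf CN^{s/d-1}\ge\beta^{-1}H_N(f_N^t|(\mu^t)^{\otimes N})$ satisfies
\[
\mathcal E'\le(C\|\nabla u^t\|_\infty-c)\,\mathcal E+c\,\mathsf CN^{s/d-1}.
\]
Gr\"onwall's lemma finishes the proof.
\end{proof}

\section{Balanced cubes}\label{s:bal}

\subsection{Local stress}
Set
\[
\vt=\tfrac12\min(1,d-s),\qquad p=d+3,\qquad\sigma=\frac{d-s}{96dp},\qquad q=s+2-\sigma,
\]
\[
L=N^\delta,\qquad M=L^{2d+2},\qquad m=\lceil M^2\rceil,\qquad\tau_r=\frac1{Nr^s},\qquad\mathfrak m_r=M\tau_r(1+\tau_r).
\]
The small number $\delta>0$ is fixed in Section \ref{ss:decay}. Until then, constants do not depend on $\delta$, provided that $N\ge N_0(\delta)$.

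All cubes are dyadic, and sums over scales are over dyadic numbers. A cube $Q$ has side $r_Q$ and center $z_Q$, and $Q^*=B(z_Q,4\sqrt d\,r_Q)$. Define
\[
U_r(z)=r^{-s}\mu_N(B(z,r)),\qquad P_r(z)=\frac{r^{-s}}{N^2}\sum_{\substack{i\ne j\\x_i,x_j\in B(z,r)}}|x_{ij}|^{-s},
\]
\[
\N_r(z)=M(1+\tau_r)+\sum_i\Big(1+\frac{|x_i-z|}r\Big)^{-q}+\frac1N\sum_{i\ne j}\Big(1+\frac{|x_i-z|+|x_j-z|}r\Big)^{-q}|x_{ij}|^{-s},
\]
and $\Theta_r=\tau_r\N_r$. Write $\N(Q)=\N_{r_Q}(z_Q)$, and similarly $\Theta(Q)$. These quantities change by bounded factors when $r$ is doubled or $z$ moves by $O(r)$. Decomposing the weights dyadically gives
\begin{equation}\label{Th}
\Theta_r\asymp\mathfrak m_r+\sum_{t\ge r}(r/t)^{2-\sigma}(U_t+P_t).
\end{equation}
Since $U_t^2\lesssim P_t+\tau_t^2$, it follows that
\begin{equation}\label{far}
U_r\le\sum_{t\ge r}\frac rt\,U_t\lesssim\Theta_r^{1/2}.
\end{equation}
Separating near and far pairs, we obtain, for each fixed $a\ge1$,
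\begin{equation}\label{loc}
\sum_{x_i\in B(z,ar)}\Big(1+\frac1N\sum_{j\ne i}|x_{ij}|^{-s}\min\Big(1,\frac r{|x_{ij}|}\Big)\Big)\lesssim_a\N_r(z).
\end{equation}
Finally, $q\ge d-\sigma$ gives
\begin{equation}\label{sum}
\sum_{r_Q=r}\N(Q)\lesssim Nr^{-\sigma}\En+r^{-d}M(1+\tau_r).
\end{equation}

For a vector field $v$ on $\T^d$, put $D_v=\sum_iv(x_i)\cdot\nabla_i$ and
\[
\A_v=\sum_i\dv v(x_i)-D_vH^0=\sum_i\dv v(x_i)+\frac\beta{2N}\sum_{i\ne j}k_v(x_i,x_j),
\]
where $k_v(x,y)=-(v(x)-v(y))\cdot\nabla\g_0(x-y)$. If $v$ is supported in $Q^*$, let $\|v\|_Q$ be the $H^p$ norm of $r_Q^{-1}v(z_Q+r_Q\,\cdot)$. Given a scale $r$, define the $1$-Lipschitz function
\[
\varrho_r(x)=\min\big(r,\ m^{-2},\ \text{distance from $x$ to its $m$-th nearest particle}\big).
\]
Let $r_{\min}=N^{-s-3-2/s}$. Let $R_0$ be a small dyadic constant, fixed in the proofs of Proposition \ref{cost} and Lemma \ref{mono}.

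\begin{mydef}\label{bal}
A cube $Q$ of side $r\in[r_{\min},R_0]$ is \emph{balanced} if both conditions below hold, and \emph{unbalanced} otherwise.
\begin{enumerate}
\item[(a)] $|\A_v|\le\epsilon_r\|v\|_Q\,\N(Q)$ for all $v\in H^p_0(Q^*;\R^d)$, where $\epsilon_r=r^{1/4}+L^{-1}$.
\item[(b)] The sum of $N^{-1}|x_{ij}|^{-s}$ over $i\neq j$ with $x_i\in Q^*$ and $|x_{ij}|\le\varrho_r(x_i)/L$ is at most $L^{-\vt/2}\N(Q)$.
\end{enumerate}
The \emph{cost} of the configuration is
\[
\D=\frac1N\sum_{Q\text{ unbalanced}}r_Q^{-1}\N(Q).
\]
\end{mydef}

\begin{lemma}\label{nn}
Let $r_i=\min_{j\ne i}|x_{ij}|$. If $Q$ is balanced and has side $r$, then
\[
\frac1N\sum_{x_i\in Q^*}\min(r,r_i)^{-s}\lesssim L^{-\vt/2}\N(Q).
\]
\end{lemma}

\begin{proof}
Indices with $r_i\le\varrho_r(x_i)/L$ are covered by (b). Every other term is at most
\[
\frac{L^s}{N\varrho_r(x_i)^s}\le L^s\Big(\tau_r+\frac{m^{2s}}N+\frac1{(m-1)N}\sum_{0<|x_{ij}|\le r}|x_{ij}|^{-s}\Big).
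\]
If $Q^*$ contains $n$ particles, then $n\tau_r\le M^{-1/2}(n^2+M)\tau_r\lesssim M^{-1/2}\N(Q)$. Now use \eqref{loc} and $L^sM^{-1/2}\le L^{-1}$.
\end{proof}

\subsection{Instability under vortices}
Fix a cube $Q$ of side $r\le R_0$, and write $\N=\N(Q)$ and $\varrho=\varrho_r$. Let $0\le\psi_Q\le1$ equal $1$ on $Q^*$, be supported in $\frac32Q^*$, and have Lipschitz constant $O(1/r)$. A \emph{vortex} is a field
\[
v(x)=\psi(|x-y|/t)\,\Omega(x-y),
\]
where $\Omega$ runs through an orthonormal basis of the antisymmetric matrices. Give it the weight
\[
\gamma(y,t)=\psi_Q(y)\,(\varrho(y)/t)^\vt\,\one_{t\le\varrho(y)/4}.
\]
Define
\[
\Gamma(F)=\sum_\Omega\iint\gamma\,(D_vF)^2\,\frac{dy\,dt}{t^{d+1}},\qquad
\G=\frac1N\sum_{\substack{i\ne j\\|x_{ij}|\le\varrho(x_i)}}\psi_Q(x_i)\Big(\frac{\varrho(x_i)}{|x_{ij}|}\Big)^\vt|x_{ij}|^{-s}.
\]
A vortex of nonzero weight moves fewer than $m$ particles, and $\varrho\asymp\varrho(y)$ on its support. Since $m\varrho^2\le r^{3/2}$, Cauchy--Schwarz gives
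\begin{equation}\label{Gam}
\Gamma(F)\lesssim r^{3/2}\sum_{x_i\in2Q^*}|\nabla_iF|^2 .
\end{equation}

\begin{lemma}\label{earn}
$\E[F^2(\G-C\N)]\lesssim\E\,\Gamma(F)$ for every bounded $F$ that is locally Lipschitz off the collision set, with gradient growing at most polynomially there.
\end{lemma}

\begin{proof}
The flow of a vortex preserves Lebesgue measure and all distances to $y$. Hence it preserves $\gamma(y,t)$, and we may integrate by parts along $D_v$ without differentiating the weight. Expanding $\E[\gamma(D_vF-\frac12FD_vH^0)^2]\ge0$ gives
\begin{equation}\label{second}
\E[\gamma(D_vF)^2]\ge\E\Big[\gamma F^2\Big(-\tfrac12D_v^2H^0-\tfrac14(D_vH^1)^2\Big)\Big].
\end{equation}
By \eqref{Gam}, $\Gamma(H^1)\lesssim\N$. It remains to integrate $D_v^2H^0$ over vortices.

For a pair $x,x'$ with $h=x-x'$, write $\delta v=v(x)-v(x')$ and
\[
J(y,t)=\sum_\Omega D_v^2\g_0(x-x')=\sum_\Omega\Big(\nabla^2\g_0(h)[\delta v,\delta v]+\nabla\g_0(h)\cdot\delta(v\cdot\nabla v)\Big).
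\]
Then
\begin{equation}\label{Jb}
|J|\lesssim|h|^{-s}\min(1,t/|h|)\,\big(\one_{|x-y|<t}+\one_{|x'-y|<t}\big).
\end{equation}

First integrate over $\R^d\times(0,\infty)$ against $t^{-\vt-d-1}dy\,dt$, with the potential $\frac1s|h|^{-s}$. The integral converges absolutely because $0<\vt<1$. The term $v\cdot\nabla v=\dv(v\otimes v)$ integrates to zero in $y$. The integral of $\sum_\Omega\delta v\otimes\delta v$ is a nonzero, nonnegative, isotropic matrix field in $h$, homogeneous of degree $2-\vt$. It is divergence-free because $v$ is. Its longitudinal eigenvalue is therefore $a|h|^{2-\vt}$ with $a>0$, and its transverse eigenvalue is $\big(1+\frac{2-\vt}{d-1}\big)a|h|^{2-\vt}$. The matrix $\nabla^2(\frac1s|h|^{-s})$ has longitudinal eigenvalue $(s+1)|h|^{-s-2}$ and transverse eigenvalue $-|h|^{-s-2}$. Thus
\begin{equation}\label{sign}
\iint J\,\frac{dy\,dt}{t^{d+1+\vt}}=-a\,(d-s-\vt)\,|h|^{-s-\vt}<0 .
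\end{equation}

Now restore the weight. Suppose $|h|\le\varrho(x)/100$. For $t\le\varrho(x)/10$, on the support of $J$,
\[
\big|\gamma(y,t)-\psi_Q(x)(\varrho(x)/t)^\vt\big|\lesssim\Big(\frac{\varrho(x)}t\Big)^\vt\,\frac{t+|h|}{\varrho(x)} .
\]
By \eqref{Jb}, replacing $\gamma$ by $\psi_Q(x)(\varrho(x)/t)^\vt$ costs $O(|h|^{-s})$. The range $t>\varrho(x)/10$ contributes $O(|h|^{-s})$ for both weights.

If instead $|h|>\varrho(x)/100$, then \eqref{Jb} bounds the whole integral by $C|h|^{-s}\min(1,r/|h|)$. In both cases errors occur only when $x$ or $x'$ lies in $2Q^*$. Summing over pairs and using \eqref{sign} and \eqref{loc},
\[
-\sum_\Omega\iint\gamma\,D_v^2H^0\,\frac{dy\,dt}{t^{d+1}}\ge c\,\G-C\N .
\]
Insert this in \eqref{second}.
\end{proof}

\subsection{Fisher information controls the cost}

\begin{prop}\label{cost}
$N\E[f^2\D]\lesssim\I(f)+N^{-1}\E f^2$.
\end{prop}

\begin{proof}
Let $\theta=\log^2N$. For a cube $Q$ of side $r$, with $\N=\N(Q)$, we prove
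\begin{equation}\label{tail}
\E[f^2\N\one_{Q\text{ unbalanced}}]\lesssim r^{3/2}\,\E\sum_{x_i\in2Q^*}|\nabla_if|^2+e^{-\theta/2}\E[f^2\N].
\end{equation}
Multiplying by $r^{-1}$ and summing over cubes then gives the proposition. Indeed, $e^{-\theta/2}$ is smaller than every power of $N$, so the last terms are handled by \eqref{sum} and \eqref{crude}. In both cases below we use the weight $\chi=\exp(-\theta(1-Y)_+)$ for a suitable function $Y$.

\emph{Failure of (a).} Let $(v_k)$ be an orthonormal basis for $\|\cdot\|_Q$. The embedding $H_0^p\subset H_0^{(d+5)/2}$ is Hilbert--Schmidt, so the rescaled $C^2$ norms $b_k$ of the $v_k$ satisfy $\sum b_k^2\lesssim1$. Put $a=(\A_{v_k})_k\in\ell^2$ and $Y=|a|/(\epsilon_r\N)$. Condition (a) fails exactly when $Y>1$. By \eqref{loc},
\[
|a_k|+|D_{v_k}\N|\lesssim b_k\N,\qquad|D_{v_k}a_l|\lesssim b_kb_l\N,\qquad|D_{v_k}Y|\lesssim b_k/\epsilon_r,
\]
\[
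\sum_k(D_{v_k}f)^2\lesssim r^2\N\sum_{x_i\in Q^*}|\nabla_if|^2,\qquad\sum_k(D_{v_k}H^1)^2\lesssim r^2\N^2 .
\]
Use $\E[\A_vF]=\E[FD_vH^1-D_vF]$ with $v=v_k$ and $F=f^2\chi a_k/\N$. Summing over $k$ and applying Young's inequality gives
\[
\E\big[f^2\chi\,\epsilon_r^2Y^2\N\big]\le Cr^2\,\E\sum_{x_i\in Q^*}|\nabla_if|^2+C\,\E\big[f^2\chi\,(r^2\N+\theta/\epsilon_r)\big].
\]
We have $\N\ge M\ge L^6$. So for $R_0$ small and $N$ large, $C(r^2\N+\theta/\epsilon_r)\le\epsilon_r^2\N/8$. The function $Y^2-\frac18$ is negative only where $\chi\le e^{-\theta/2}$. Since $r^2\epsilon_r^{-2}\le r^{3/2}$, we obtain \eqref{tail} for the event $Y>1$.

\emph{Failure of (b).} Let $\xi(u)=\min(1,(2u/L-1)_+)$ and
\[
\mathcal S=\frac1N\sum_{i\ne j}\psi_Q(x_i)\,\xi\Big(\frac{\varrho(x_i)}{|x_{ij}|}\Big)|x_{ij}|^{-s},\qquad Y=L^{\vt/2}\mathcal S/\N .
\]
Then $\mathcal S\lesssim\N$ and $\G\gtrsim L^\vt\mathcal S$, and the failure of (b) implies $Y>1$. We claim that
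\begin{equation}\label{GY}
\Gamma(\N)+\Gamma(\mathcal S)\lesssim\N(\N+\G).
\end{equation}

Let $T_i$ and $T_{ij}$ be the one-body and two-body terms of $\N$, and let $B=B(y,t)$ be the support of a vortex. Then $|D_vT_i|\lesssim T_i\,(t/r)\one_B(x_i)$. The derivative of the $(i,j)$ term of $\N$ is bounded by $CT_{ij}$ times
\[
\big(\min(1,t/|x_{ij}|)+t/r\big)\big(\one_B(x_i)+\one_B(x_j)\big).
\]
For the $(i,j)$ term of $\mathcal S$, one adds to this factor $(t/\varrho(x_i))(\one_B(x_i)+\one_B(x_k))$. Here $x_k$ is the $m$-th nearest particle to $x_i$, and it appears only when $|x_{ik}|=\varrho(x_i)$, in which case $\varrho(x_k)\le2\varrho(x_i)$.

The squares of these factors have $\gamma\,t^{-d-1}dy\,dt$-integral $O(1)$, with the exception of
\[
\iint\gamma\,\min(1,t/|x_{ij}|)^2\,\one_B(x_i)\,\frac{dy\,dt}{t^{d+1}}\lesssim1+\psi_Q(x_i)\Big(\frac{\varrho(x_i)}{|x_{ij}|}\Big)^\vt
\]
and its symmetric counterpart. Cauchy--Schwarz with the weights $T_i,T_{ij}$ proves \eqref{GY}.

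Thus $\Gamma(Y)\lesssim L^\vt(1+\G/\N)$. Apply Lemma \ref{earn} to $F=f\chi$. Since $\theta^2L^\vt=o(M)$, the term containing $\Gamma(\chi)$ is absorbed, and
\[
\E[f^2\chi^2(\G-C\N)]\lesssim\E\,\Gamma(f).
\]
Where $Y\ge\frac12$, we have $\G\gtrsim L^{\vt/2}\N$, so $\G-C\N\ge\N$. Elsewhere $\chi^2\le e^{-\theta}$. Together with \eqref{Gam}, this proves \eqref{tail}.
\end{proof}

\section{Regularity of configurations}\label{s:reg}

In this section we fix a configuration with $\En\le N^{s(s+3)}$.

\subsection{A monotonicity formula}
Let $w_\rho(x)=(\rho^2+|x|^2)^{-s/2}$ and $v_\rho(x)=x\,w_\rho(x)$. On $\R^d\times\R^d$, set
\[
k_\rho(x,y)=(v_\rho(x)-v_\rho(y))\cdot(x-y)\,|x-y|^{-s-2}.
\]

\begin{lemma}\label{pos}
For every smooth, compactly supported density $\nu\ge0$ on $\R^d$,
\[
\iint k_\rho\,d\nu\,d\nu\gtrsim\rho^{-s}\iint_{B(0,2\rho)^2}|x-y|^{-s}\,d\nu\,d\nu .
\]
\end{lemma}

\begin{proof}
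If $s>d-2$, work on $\R^{d+1}\ni Z=(x,\zeta)$ with the measure $d\lambda=|\zeta|^{s+1-d}dZ$. If $s=d-2$, work on $\R^d$ with Lebesgue measure $\lambda$. In both cases $\lambda$ is homogeneous of degree $s+2$. The potential $h=\frac1s|Z|^{-s}*\nu$ satisfies $\int\nabla h\cdot\nabla\varphi\,d\lambda=c\int\varphi\,d\nu$ for some $c>0$ \cite{CS}.

Put $t=|Z|$ and $w=(\rho^2+t^2)^{-s/2}$. Test the equation with $\varphi=w\,Z\cdot\nabla h$. This is the stress-energy identity of \cite{Du,Se} for the field $wZ$, whose divergence with respect to $\lambda$ is $(s+2)w+tw'$. It reads
\[
c\iint k_\rho\,d\nu\,d\nu=\int\Big((sw+tw')|\nabla h|^2-2tw'(\partial_th)^2\Big)d\lambda .
\]
Here $w'\le0$ and $sw+tw'=s\rho^2(\rho^2+t^2)^{-s/2-1}$. So the right side is at least a constant times $\rho^{-s}\int_{|Z|<4\rho}|\nabla h|^2d\lambda$.

Let $\nu'$ be the restriction of $\nu$ to $B(0,2\rho)$. Let $h'$ be its potential and $\mathcal P=\int h'd\nu'$ its energy. Take a cutoff $\varphi\ge0$ equal to $1$ on $|Z|\le3\rho$ and vanishing for $|Z|\ge4\rho$. On the support of $\nabla\varphi$ we have $h'\lesssim\rho^{-s}\nu'(\R^d)$. Also $\rho^{-s}\nu'(\R^d)^2\lesssim\mathcal P$. Hence $\int|\nabla(\varphi h')|^2d\lambda\lesssim\mathcal P$, and
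\[
c\,\mathcal P\le c\int\varphi h'\,d\nu=\int\nabla h\cdot\nabla(\varphi h')\,d\lambda\lesssim\mathcal P^{1/2}\Big(\int_{|Z|<4\rho}|\nabla h|^2d\lambda\Big)^{1/2}.\qedhere
\]
\end{proof}

Call a cube \emph{singular} if it is unbalanced and $\Theta(Q)\ge r_Q^\vt$.

\begin{lemma}\label{mono}
Let $r_{\min}\le\rho\le R\le R_0$. Suppose that no cube containing $z$ with side in $[\rho,R]$ is singular. Then
\[
\Theta_\rho(z)+\sum_{\rho\le r\le R}U_r(z)\lesssim\Theta_R(z)+R^\vt+\mathfrak m_\rho .
\]
\end{lemma}

\begin{proof}
At an unbalanced scale $r$ we have $U_r+\Theta_r+\Theta_{r/2}\lesssim r^\vt$. Split $[\rho,R]$ into maximal runs of balanced scales. The terms $r^\vt$ and $\mathfrak m_r$ form geometric series. So it suffices to prove the bound without $R^\vt$ when all the cubes are balanced.

Take $z=0$ and put $\Theta_*=\max_{\rho\le r\le R}\Theta_r$. There are $O(\log N)$ scales. Let $v=\psi(|x|/R)v_\rho$. A dyadic partition of unity writes $v=\sum_{\rho\le r\le R}r^{-s}v^{(r)}$, where $v^{(r)}$ is supported in $B(0,r)$ and has norm $O(1)$ for the cube of side $r$. By Definition \ref{bal}(a),
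\begin{equation}\label{up}
N^{-1}|\A_v|\lesssim\sum_r\epsilon_r\Theta_r\lesssim(R^{1/4}+o(1))\Theta_* .
\end{equation}

We now bound $\A_v$ from below. Since $\dv v_\rho\ge(d-s)w_\rho$,
\[
\int\dv v\,d\mu_N\ge c\sum_{\rho\le r\le R}U_r-C\Theta_R .
\]
By \eqref{far}, the pairs with one point outside $B(0,2R)$ contribute to $\A_v/N$ at most
\[
CR^{-1}\Theta_R^{1/2}\int|v|\,d\mu_N\lesssim\Theta_R^{1/2}\sum_{\rho\le r\le R}\frac rRU_r\lesssim(\Theta_R\Theta_*)^{1/2}.
\]
The field $v-v_\rho$ has Lipschitz constant $O(R^{-s})$. So for pairs inside $B(0,2R)$ we may replace $k_v$ by $k_\rho$, with an error $O(P_{2R})=O(\Theta_R)$.

To apply Lemma \ref{pos}, put $t_i=\rho+|x_i|$ and $L'=L^{\vt/(2s+2)}$. Smear each particle of $B(0,2R)$ smoothly over a ball of radius $\eta_i=\min(r_i,t_i)/L'$. Near $x_i$ we have $|k_\rho(x,y)|\lesssim t_i^{-s}|x-y|^{-s}$. By Lemma \ref{nn} at the scale $r\asymp t_i$, the self-interactions total at most
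\[
CN^{-2}\sum_it_i^{-s}\eta_i^{-s}\lesssim L'^sL^{-\vt/2}\sum_r\Theta_r=o(1)\Theta_* .
\]
Next, $|\nabla v_\rho|\lesssim t_i^{-s}$ and $|v_\rho|\lesssim t_i^{1-s}$ near $x_i$. Distinguish whether $|x_{ij}|\le\frac12\max(t_i,t_j)$ or not. In both cases, smearing changes $k_\rho(x_i,x_j)$ by at most $C(b_{ij}+b_{ji})/L'$, where
\[
b_{ij}=t_i^{-s}|x_{ij}|^{-s}\min(1,t_i/|x_{ij}|).
\]
By \eqref{loc}, $N^{-2}\sum b_{ij}\lesssim\sum_r\Theta_r$, so this error is also $o(1)\Theta_*$. The right side in Lemma \ref{pos} is at least $cP_\rho$. Comparing with \eqref{up},
\[
P_\rho+\sum_{\rho\le r\le R}U_r\lesssim\Theta_R+(\Theta_R\Theta_*)^{1/2}+(R_0^{1/4}+o(1))\Theta_* .
\]
The same bound holds with $\rho$ replaced by any scale in $[\rho,R]$. By \eqref{Th}, we also have $\Theta_*\lesssim\mathfrak m_\rho+\Theta_R+\max_{\rho\le r\le R}(U_r+P_r)$. For $R_0$ small, $\Theta_*$ can be absorbed.
\end{proof}

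From now on $R_0$ is fixed, and constants may depend on it.

\subsection{Non-concentration of mass}

\begin{lemma}\label{nonc}
For $1/L\le r\le1$, the cubes of side $r$ with $\Theta(Q)>r^\sigma$ have total $\mu_N$-mass at most $Cr^\sigma(\En+\D)$.
\end{lemma}

\begin{proof}
We may assume that $r$ is small. Call a cube of side $r$ \emph{dense} if its mass exceeds $r^{s+3\sigma}$. By \eqref{sum}, at most $Cr^{-s-2\sigma}\En$ cubes satisfy $\Theta(Q)>r^\sigma$. Those that are not dense have total mass $O(r^\sigma\En)$.

To treat the dense cubes, take a dyadic $K\asymp r^{-1/(8p)}$ and put $R=Kr$. Then $K^p\epsilon_R\lesssim1$ and $r^{3\sigma}\asymp K^{-(d-s)/(4d)}$. Unbalanced cubes of side $R$ have total mass $O(R\D)$. By \eqref{sum}, it is enough to show that the dense subcubes of a balanced cube $Q$ of side $R$ have mass
\begin{equation}\label{dense}
O\big(K^{-(d-s)/(4d)}\N(Q)/N\big).
\end{equation}
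Let $u=R^{-s}\mu_N(Q)$. By \eqref{far}, $\mu_N(Q)\lesssim u^{-1}\N(Q)/N$, which settles the case $u\ge K^{(d-s)/2}$. Otherwise, the number $k$ of dense subcubes satisfies
\[
k\le uK^sr^{-3\sigma}\lesssim K^{d-(d-s)/4}.
\]

Rescale $Q$ to unit size, and let $z_1,\dots,z_k$ be the centers of the dense subcubes. Consider the optimal transport from the uniform measure on the unit ball to $\frac1k\sum\delta_{z_l}$ \cite{Br}. Its dual potential is a convex $1$-Lipschitz function $\Phi$ on $\R^d$ whose subdifferential at each $z_l$ has volume at least $c/k$. That subdifferential contains a segment of length $ck^{-1/d}$. So the mean of $\Phi-\Phi(z_l)$ on $\partial B(z_l,t)$ is at least $ctk^{-1/d}$. By convexity,
\[
\Delta\Phi(B(z_l,t))\ge t^{-1}\int_{\partial B(z_l,t)}(\Phi-\Phi(z_l))\gtrsim t^{d-1}k^{-1/d}.
\]
Mollify $\Phi$ with a nonnegative kernel at scale $1/K$ that is at least $cK^d$ on $B(0,2\sqrt d/K)$. The result $\Phi_K$ is convex and satisfies $\Delta\Phi_K\gtrsim Kk^{-1/d}$ on every dense subcube.

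Multiply $\nabla\Phi_K$ by a smooth cutoff equal to $1$ on $Q$ and supported in $Q^*$, and scale back. This gives a field $v$ with $\|v\|_Q\lesssim K^p$. By the monotonicity of $\nabla\Phi_K$,
\[
k_v(x,y)\ge-C|x-y|^{-s}\min(1,R/|x-y|).
\]
If the dense subcubes contain $n$ particles, then \eqref{loc} and Definition \ref{bal}(a) give
\[
cKk^{-1/d}n-C\N(Q)\le\A_v\lesssim\N(Q).
\]
This is \eqref{dense}.
\end{proof}

\subsection{The energy}
Let $\Delta_R(z)$ be the sum of $\N(Q')/N$ over the unbalanced cubes $Q'$ of side at most $R$ that meet $B(z,R)$.

\begin{lemma}\label{locen}
Let $1\le T\le N^{s(s+3)+1}$, and choose a dyadic $\ell_T$ with $\tau_{\ell_T}\asymp\sqrt T/M$. Suppose that $L\ell_T\le R\le R_0$ and $\Theta_R(z)\le T$. For $x_i\in B(z,R)$, let $a_i$ be the side of the largest singular cube of side at most $R$ containing $x_i$, or $0$ if there is none. Put
\[
\mathsf u_i=\sum_{\max(a_i,\ell_T)<r\le R}U_r(x_i).
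\]
Then $\mathsf u_i\lesssim T$, and $\Theta_r(x_i)\lesssim T$ at the scales in this sum. Moreover,
\[
P_R(z)\lesssim\tau_R\sum_{x_i\in B(z,R)}(\mathsf u_i+\sqrt T)+L^{-\vt/2}\Theta_R(z)+R^{-s}\Delta_R(z).
\]
\end{lemma}

\begin{proof}
We have $\ell_T\ge r_{\min}$ and $\mathfrak m_{\ell_T}\lesssim\sqrt T+T/M$. So the first assertions follow from Lemma \ref{mono}.

For the last one, we may assume that the cube of side $R$ containing $z$ is balanced, since otherwise $P_R\lesssim R^{-s}\Delta_R$. There are three kinds of pairs.

Pairs with $|x_{ij}|\le a_i$ contribute $O(R^{-s}\Delta_R)$, by \eqref{loc}. Pairs with $|x_{ij}|>\max(a_i,\ell_T)$ give the first term, where $\sqrt T$ accounts for distances in $(R,2R]$.

Finally, suppose that $a_i<|x_{ij}|\le\ell_T$. By \eqref{far}, the ball $B(x_i,L\ell_T)$ contains $O(\sqrt T/\tau_{L\ell_T})=O(L^sM)$ particles, which is fewer than $m$. Also $L\ell_T\le m^{-2}$. Hence $\varrho_R(x_i)\ge L|x_{ij}|$, and Definition \ref{bal}(b) applies to these pairs.
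\end{proof}

\begin{prop}\label{energy}
$\En\lesssim1+\D$.
\end{prop}

\begin{proof}
Apply Lemma \ref{locen} with $R=R_0$ and $T=C\En$, at boundedly many centers such that the balls of radius $R_0/2$ cover the torus. Absorbing the term $L^{-\vt/2}\En$, we get
\[
\En\lesssim\D+\sqrt\En+\frac1N\sum_i\mathsf u_i .
\]
By \eqref{far}, each scale in $\mathsf u_i$ contributes $O(\sqrt\En)$. If $\En\ge\log^3N$, then $\mathsf u_i\lesssim\sqrt\En\log N=o(\En)$, and we are done.

Otherwise, choose a dyadic $r\asymp\En^{-2/\sigma}$ in $[1/L,R_0]$. Applying Lemma \ref{mono} below the scale $r$ gives
\[
\mathsf u_i\lesssim\sqrt\En\log(2\En)+\min(\Theta_r(x_i),\En)+\En/M .
\]
By Lemma \ref{nonc}, the middle term has average at most $C+C\En r^\sigma(\En+\D)\lesssim1+\D$. The other two terms are absorbed.
\end{proof}

\subsection{Decay}\label{ss:decay}
Given $0<\kappa\le\sigma$, let $\ell$ be the smallest dyadic number with $M\tau_\ell\le\ell^\kappa$. Thus $N\ell^{s+\kappa}\asymp M$. For $\delta$ small in terms of $\kappa$,
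\begin{equation}\label{scales}
M^6(M/N)^{1/s}\le\ell\le M^{-3}.
\end{equation}
A cube $Q$ of side $r\in[\ell,R_0]$ is \emph{bad} if $\Delta_r(z)\ge r^{s+\vt}$ for some $z\in Q$. Singular cubes of these sizes are bad.

Set $b=\max(s+\vt-1,s/2)$, so that $0<b<s$ and $b\le d-1$. A bad cube satisfies $r^b\le r^{-1}\Delta_r(z)$. Each unbalanced cube is counted by $O(1)$ cubes at each larger or equal scale. Hence
\begin{equation}\label{bad}
\sum_{Q\text{ bad}}r_Q^b\lesssim\D .
\end{equation}

\begin{prop}\label{decay}
For every $\Lambda\ge1$ there are $\Lambda'\ge\Lambda$ and $\kappa_0>0$ with the following property, for all $\kappa\le\kappa_0$, $\delta$ small and $N$ large. Let $Q'\subset Q$ with $r_{Q'}\ge\ell$. Suppose that $\Theta(Q)\le\Lambda r_Q^\kappa$ and that no cube $Q''$ with $Q'\subset Q''\subset Q$ is bad. Then $\Theta(Q')\le\Lambda'r_{Q'}^\kappa$.
\end{prop}

\begin{proof}
Fix $z\in Q'$, and put $\rho=r_{Q'}$ and $R=r_Q$. After changing $\Lambda$ by a constant factor, we may assume $R\le R_0$. Note that $\mathfrak m_\rho\le2\rho^\kappa$. By Lemma \ref{mono}, $\Theta_r(z)\le T:=C\Lambda$ for all $r\in[\rho,R]$. Lemma \ref{locen} then gives
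\[
P_r\lesssim TU_r+L^{-\vt/2}\Theta_r+r^\vt .
\]
Let $S(r)=\sum_{\rho\le t\le r}\Theta_t$. By \eqref{Th},
\[
S(r)\lesssim\mathfrak m_\rho+\Theta_r+\sum_{\rho\le t\le r}(U_t+P_t).
\]
Insert the bound on $P_t$, and use Lemma \ref{mono} to sum the $U_t$. We obtain
\[
S(r)\le C_\Lambda(\Theta_r+r^\kappa),
\]
with $C_\Lambda\geq1$ independent of $\kappa$. Since $\Theta_r=S(r)-S(r/2)$, it follows that
\[
S(r/2)\le(1-C_\Lambda^{-1})S(r)+r^\kappa .
\]
If $2^{-\kappa}\ge1-(2C_\Lambda)^{-1}$, induction from $r=R$ gives $S(r)\le C_\Lambda(\Lambda+2)r^\kappa$.
\end{proof}

We now fix the remaining parameters. By Proposition \ref{energy}, there is $\Lambda_0\ge1$ such that $\D\le1$ implies $\Theta(\T^d)\le\Lambda_0$. Put $\Lambda_1=\Lambda_0'$ and $\Lambda_2=\Lambda_1'$. Fix $\kappa\le\sigma$ admissible for both $\Lambda_0$ and $\Lambda_1$, and then fix $\delta$. Constants may now depend on these choices.

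A cube of side $r\ge\ell$ is \emph{calm} if $\Theta(Q)\le\Lambda_1r^\kappa$, and \emph{crowded} if $\Theta(Q)>\Lambda_2r^\kappa$. We use the following notation.
\begin{itemize}
\item For $x\in Q$, $\mathsf b_Q(x)$ is the proportion of $y\in Q$ such that the segment $[x,y]\subset Q$ meets a crowded cube contained in $Q$. The whole torus is viewed as the cube $[0,1)^d$.
\item $\mathsf n_r$ is the total $\mu_N$-mass of the non-calm cubes of side $r$.
\item $\mathcal Z$ is the union of all non-calm cubes.
\item $u_i=\frac1N\sum_{j\ne i}|x_{ij}|^{-s}$.
\end{itemize}
Define
\begin{equation}\label{W}
\W=\sum_{Q\text{ calm}}\int_Q\mathsf b_Q\,d\mu_N+\sum_{\ell\le r\le1}\mathsf n_r+\mathsf n_\ell\log N+\frac1N\sum_{x_i\in\mathcal Z}u_i .
\end{equation}
These definitions make sense for every configuration, and $\W\lesssim\log N+\En$ always holds.

\begin{prop}\label{WD}
If $\En\le N^{s(s+3)}$, then $\W\lesssim\D$.
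\end{prop}

\begin{proof}
Let $Q$ be calm, of side $r$, and let $Q_j$ be its maximal bad subcubes. By Proposition \ref{decay}, they cover all crowded subcubes of $Q$. The same proposition, applied to their ancestors, gives $\mu_N(B(z_{Q_j},t))\lesssim t^s$ for $r_{Q_j}\le t\lesssim r$. The proportion of segments from $x$ that meet $Q_j$ is at most $C\min(1,r_{Q_j}/|x-z_{Q_j}|)^{d-1}$. Since $b\le d-1$ and $b<s$,
\[
\int_Q\mathsf b_Q\,d\mu_N\lesssim\sum_j\sum_{r_{Q_j}\le t\le r}(r_{Q_j}/t)^{d-1}t^s\lesssim r^{s-b}\sum_jr_{Q_j}^b .
\]
By \eqref{bad}, the first term of \eqref{W} is $O(\D)$.

Next we show that, for $\sigma'=\min(\sigma,s-b)$,
\begin{equation}\label{nr}
\mathsf n_r\lesssim\max(r,1/L)^{\sigma'}(1+\D).
\end{equation}
For $r\ge1/L$, this follows from Lemma \ref{nonc} and Proposition \ref{energy}. For smaller $r$, let $r_*$ be the smallest dyadic number above $1/L$. Discard the cubes of side $r_*$ with $\Theta>r_*^\sigma$; their mass is bounded by Lemma \ref{nonc}. In the remaining ones, Proposition \ref{decay} with $\Lambda_0$ shows that the non-calm cubes lie in maximal bad subcubes $Q_j$, each of mass $O(r_{Q_j}^s)$. Their total mass is $O(r_*^{s-b}\D)$. This proves \eqref{nr}.

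If $\D>1$, we conclude by \eqref{nr} and $\frac1N\sum u_i\le\En\lesssim\D$.

If $\D\le1$, apply Proposition \ref{decay} to the whole torus. It shows that $\mathcal Z$ is covered by the maximal bad cubes $Q_j$. It also gives $\Theta(Q')\lesssim r_{Q'}^\kappa$ for every $Q'\supset Q_j$. So the part of $u_i$ coming from distances larger than $r_{Q_j}$ is bounded on $Q_j$. By \eqref{loc} and \eqref{bad},
\[
\frac1N\sum_{x_i\in\mathcal Z}(1+u_i)\lesssim\sum_jr_{Q_j}^s\lesssim\D^{s/b}.
\]
In particular $\mathsf n_r\lesssim\D^{s/b}$. Interpolating with \eqref{nr} gives
\[
\mathsf n_r\lesssim\D\,\max(r,1/L)^{\sigma'(1-b/s)}.
\]
This bounds the two middle terms of \eqref{W} by $C\D$.
\end{proof}

\section{One-particle entropies}\label{s:one}

We now prove Proposition \ref{comp}. Fix $i$ and $Y=(x_j)_{j\ne i}$. Let $\pi\propto e^{-W}dx$ be the conditional law of $x_i$, and let $h=f(\cdot,Y)$. A superscript $Y$ denotes a quantity computed without particle $i$, with the same value of $N$. Since $\N^Y\le\N$, every $Y$-crowded cube is crowded, and $\mathsf b_Q^Y\le\mathsf b_Q$.

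\subsection{Dyadic decomposition}
For a cube $Q$ of side $r$, put
\[
W_Q=\frac\beta N\sum_{j\ne i,\ x_j\in Q^*}\g_0(\cdot-x_j)\ge0,\qquad
\omega_Q=1+\frac1N\sum_{j\ne i}\frac r{(r+|x_j-z_Q|)^{s+1}} .
\]
The mean of $W_Q$ on $Q$ and the oscillation of $W-W_Q$ on $Q$ are both $O(\omega_Q)$. By Jensen's inequality, each child $Q'$ of $Q$ satisfies $\log(\pi(Q)/\pi(Q'))\lesssim\omega_Q$. If $\Theta^Y(Q)\lesssim1$, then $\omega_Q\lesssim1$ by \eqref{far}, and
\begin{equation}\label{cmp}
\frac{\pi(dx)}{\pi(Q)}\lesssim\frac{dx}{|Q|}\ \text{ on }Q,\qquad
\frac{dx}{|Q|}\lesssim\frac{\pi(dx)}{\pi(Q)}\ \text{ on }Q\cap\{W_Q\lesssim1\}.
\end{equation}

Let $h_Q^2$ be the $\pi$-mean of $h^2$ on $Q$. By martingale convergence,
\[
\Ent_\pi(h^2)=\sum_Qe_Q,\qquad e_Q=\sum_{Q'\text{ child of }Q}\pi(Q')h_{Q'}^2\log(h_{Q'}^2/h_Q^2).
\]
On a finite space with smallest weight $p_*$, \eqref{roth} gives $\Ent(a^2)\le(2+\log\frac1{p_*})\Var a$. For $a\ge0$ we also have $\pi(Q')(h_{Q'}-a)^2\le\int_{Q'}(h-a)^2d\pi$. Hence
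\begin{equation}\label{eQ}
e_Q\lesssim\omega_Q\inf_a\int_Q(h-a)^2d\pi .
\end{equation}

Call the cubes of side $\ell$ \emph{cells}. Let $\bar h$ equal, on each cell, a median of $h$ for Lebesgue measure. Let $G$ be the union of the cells that are not $Y$-crowded. For each such cell $Q$, the ball $Q^*$ contains $O(M)$ particles. Set
\[
\rho_0=(M/N)^{1/s},\qquad\rho_1=M^2\rho_0,\qquad\rho_2=M^2\rho_1 .
\]
By \eqref{scales}, $M^2\rho_2\le\ell$. Let $\mathcal F$ be the set of points at distance at least $\rho_0$ from $Y$, and put
\[
w(x)=\sum_{j\ne i,\ |x-x_j|\le\rho_1}\big(1+N^{-1}|x-x_j|^{-s}\big).
\]

\subsection{Cubes larger than a cell}
We claim that, for $r=r_Q>\ell$,
\begin{equation}\label{large}
e_Q\lesssim r^2\int_Q|\nabla h|^2d\pi+\omega_Q\int_Q\mathsf b_Q^Yh^2\,d\pi+\int_{Q\cap G}(h-\bar h)^2d\pi .
\end{equation}
If $Q$ is $Y$-crowded, then $\mathsf b^Y_Q=1$, and this is \eqref{eQ}. Otherwise $\omega_Q\lesssim1$, and
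\[
e_Q\lesssim\frac1{\pi(Q)}\iint_{Q^2}(h(x)-h(y))^2\,d\pi\,d\pi .
\]
By \eqref{cmp} and symmetry, the pairs whose segment meets a $Y$-crowded subcube give the second term of \eqref{large}. For the other pairs we replace $h$ by $\bar h$, at the price of the third term.

Call a cell $Q_1\subset Q$ \emph{regular} if no cube between $Q_1$ and $Q$ is $Y$-crowded. On $Q_1\cap\mathcal F$ we then have
\[
W_Q\lesssim M\tau_{\rho_0}+\sum_{\ell\le t\le r}t^\kappa\lesssim1 .
\]
Let $Q_1,Q_2$ be regular cells with a common face, and let $x,y$ be independent uniform points in them. With probability at least $\frac14$, both $h(x)\ge\bar h(Q_1)$ and $h(y)\le\bar h(Q_2)$. The segment $[x,y]$ leaves $\mathcal F$ with probability $O(M(\rho_0/\ell)^{d-1})=o(1)$. Each point $(1-t)x+ty$ has density $O(\ell^{-d})$. Integrating $\nabla h$ along the segment, and then exchanging the two cells, gives
\[
|\bar h(Q_1)-\bar h(Q_2)|^2\lesssim\ell^{2-d}\int_{(Q_1\cup Q_2)\cap\mathcal F}|\nabla h|^2dx .
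\]
Almost every remaining segment in $Q$ crosses a chain of $O(r/\ell)$ regular cells, consecutive ones having a common face. A uniformly chosen segment meets a given cell with probability $O((\ell/r)^{d-1})$. Cauchy--Schwarz and both parts of \eqref{cmp} now give the first term of \eqref{large}.

\subsection{Cells and their subcubes}
If $W$ oscillates by at most $1$ on $Q$, the usual Poincar\'e inequality gives $e_Q\lesssim r_Q^2\int_Q|\nabla h|^2d\pi$.

Let $x$ be at distance $\mathsf r$ from $Y$. Every cube containing $x$ of side at most $c\,\mathsf r^{s+1}$ is of this kind. Put
\[
u'(x)=\frac1N\sum_{j\ne i}|x-x_j|^{-s}\min(1,\ell/|x-x_j|).
\]
Then $\log(1/\mathsf r)\lesssim\log N+u'(x)$. So the sum of $\omega_Q$ over the other cubes $Q\ni x$ of side at most $\ell$ is $O(\log N+u'(x))$. On $G$ we have $u'\lesssim1+w$. Use \eqref{eQ} with $a=\bar h$ in $G$ and $a=0$ outside $G$. We obtain
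\begin{equation}\label{small}
\sum_{r_Q\le\ell}e_Q\lesssim\ell^2\int|\nabla h|^2d\pi+\log N\int_G(1+w)(h-\bar h)^2d\pi+\int_{G^c}(\log N+u')h^2\,d\pi .
\end{equation}

\subsection{Oscillation inside a cell}
Small cages can occur inside $G$. We open them by moving the particles that form them. Let
\[
\mathcal J=\sum_i\E\big[\one_{x_i\in G}\,(1+w(x_i))\,(f-\bar h(x_i))^2\big],
\]
where $G$, $w$ and $\bar h$ depend on $i$ and $Y$.

\begin{lemma}\label{micro}
$\mathcal J\lesssim M^3\ell^2\,\I(f)+N\E[f^2\mathsf n_\ell]$.
\end{lemma}

\begin{proof}
Fix $i$ and a cell $Q$. Let $\chi=\psi\big(\Theta^Y(Q)/(2\Lambda_2\ell^\kappa)\big)$. It equals $1$ when $Q\subset G$, and on $\mathcal T=\{0<\chi<1\}$ the cell is crowded. When $\chi>0$, we have $\N^Y(Q)\lesssim M$, and \eqref{cmp} holds with its second part valid on $Q\cap\mathcal F$.

Suppose that $\chi>0$ and $w(x)=0$. The proportion of $y\in Q$ with $[x,y]\not\subset\mathcal F$ is $O(M(\rho_0/\rho_1)^{d-1})=o(1)$. Comparing $h(x)$ with the values of $h$ on either side of the median gives
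\[
|h(x)-\bar h|\lesssim\int_{Q\cap\mathcal F}|\nabla h(y)|\,|x-y|^{1-d}dy .
\]
By Young's convolution inequality,
\begin{equation}\label{free}
\frac{\pi(Q)}{|Q|}\int_{Q\cap\{w=0\}}(h-\bar h)^2dx\lesssim\ell^2\int_Q|\nabla h|^2d\pi .
\end{equation}

Call $y\in Q$ \emph{admissible} if $w(y)=0$ and $|y-x_i|\ge2\rho_2$. When $\chi>0$, at least half of $Q$ is admissible. Write
\[
\langle F\rangle=\E\Big[\one_{x_i\in Q}\,\frac1{|Q|}\int_{y\text{ admissible}}F\,dy\Big].
\]
If $F=F(y,Y)\ge0$ vanishes where $\chi=0$, then \eqref{cmp} gives
\begin{equation}\label{swap}
\langle F(y,Y)\rangle\lesssim\E[\one_{x_i\in Q}F(x_i,Y)].
\end{equation}

Let $\phi=f(x_i,Y)-f(y,Y)$, and let $\mathbf v$ be the field of Lemma \ref{push} with the present $\rho_1,\rho_2$. Its flow fixes $x_i$ and preserves admissibility. Where $\chi>0$, we have $\Sigma\lesssim M$ by \eqref{loc}, and so
\[
\rho_1(\dv\mathbf v-\mathbf v\cdot\nabla H)\ge c\,w(x_i)-C/M .
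\]
The field acts on $Y$ with Lipschitz constant $O(1/\rho_1)$, so $\rho_1|\mathbf v\cdot\nabla\chi|\lesssim\one_{\mathcal T}$. Also
\[
2\rho_1|\phi\,\mathbf v\cdot\nabla\phi|\le\frac{\phi^2}M+CM^2\rho_1^2\sum_{j\ne i,\ x_j\in Q^*}|\nabla_j\phi|^2 .
\]
Integrate by parts in $Y$ against $\chi^2\phi^2$. Since $w\ge1$ wherever $w\ne0$, the terms $\phi^2/M$ are absorbed on that set. With $w=w(x_i)$, we get
\[
\langle\chi^2\phi^2(1+w)\rangle\lesssim\langle\chi^2\phi^2\one_{w=0}\rangle+M^2\rho_1^2\Big\langle\chi^2\sum_{j\ne i,\ x_j\in Q^*}|\nabla_j\phi|^2\Big\rangle+\langle\phi^2\one_{\mathcal T}\rangle .
\]

Sum over $i$ and $Q$. By \eqref{free} and \eqref{cmp}, the first term gives $O(\ell^2\I(f))$. By \eqref{swap}, the second gives $O(M^3\rho_1^2\I(f))$, because only $O(M)$ indices $i$ contribute for each $Q$. Again by \eqref{swap}, the third gives $O(N\E[f^2\mathsf n_\ell])$.

Finally, write $f-\bar h=\phi+(h(y)-\bar h)$. When $\chi>0$, we have $\int_Q(1+w)\,d\pi\lesssim M\pi(Q)$. So by \eqref{free}, the term $h(y)-\bar h$ contributes $O(M\ell^2\I(f))$ to $\mathcal J$.
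\end{proof}

\begin{proof}[Proof of Proposition \ref{comp}]
Sum \eqref{large} over the $O(\log N)$ scales above $\ell$, and add \eqref{small}. Then take expectations and sum over $i$. On calm cubes, use $\omega_Q\lesssim1$ and $\mathsf b_Q^Y\le\mathsf b_Q$. On non-calm cubes, use $\mathsf b_Q^Y\le1$ and $\sum_{Q\ni x_i}(\omega_Q-1)\lesssim u_i$. This gives
\[
\sum_i\E\Ent_i(f^2)\lesssim\I(f)+\mathcal J\log N+N\E[f^2\W]\lesssim\I(f)+N\E[f^2\W].
\]
The last step uses Lemma \ref{micro} and \eqref{scales}.

Where $\En\le N^{s(s+3)}$, Proposition \ref{WD} gives $\W\lesssim\D$. Elsewhere $\W\lesssim\En\le N^{-s-3}\En^{1+1/s}$. Proposition \ref{cost} and \eqref{crude} complete the proof.
\end{proof}

\appendix
\section{Factorization of entropy}

We prove Proposition \ref{AT} by the martingale method of Lu and Yau \cite{LY}. We use one result of Wu \cite{Wu}. Suppose that, for a measure on at most $N$ coordinates, changing one coordinate moves the conditional law of any other by at most $1/(2N)$ in total variation. Then
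\begin{equation}\label{dob}
\Var F\le2\sum_k\E\Var_kF ,
\end{equation}
where $\Var_k$ is the variance conditional on all coordinates but the $k$-th.

Up to a positive factor, $\g=\int_0^\infty t^{(d-s)/2-1}(p_t-1)\,dt$, where $p_t$ is the heat kernel. Cutting this integral at a small time shows that a fixed function $g=\beta\g+\mathrm{const}$ has, for every $\varepsilon>0$, a decomposition
\[
g=g_1+g_2,\qquad g_1,g_2\ge0,\qquad\|g_1\|_{L^1}\le\varepsilon,
\]
with $g_2$ continuous and positive definite.

Condition $\P$ on the positions of any $N-n$ particles. The others have law
\[
\P'\propto\exp\Big(-\frac1N\sum_{i<j}g(x_{ij})\Big)\nu^{\otimes n}.
\]
Since $g\ge0$ is integrable, Jensen's inequality shows that the probability measure $\nu$ has density $O(1)$. Write the free particles as $(x,Y)$. Given $Y$, the density of $x$ with respect to $\nu$ is
\[
p_Y=\frac{e^{-W_Y}}{\int e^{-W_Y}d\nu}\lesssim1,\qquad W_Y=\frac1N\sum_{y\in Y}g(\cdot-y).
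\]
All constants below are uniform in the conditioning.

\begin{lemma}\label{lap}
There is $\varepsilon>0$ such that, if $|\varphi|\le\varepsilon$, the function $G=N\int\varphi\,p_Y\,d\nu$ satisfies
\[
\log\E'e^{G-\E'G}\lesssim\alpha^2,\qquad\alpha^2:=N\|\varphi\|_{L^2(\nu)}^2 .
\]
\end{lemma}

\begin{proof}
\emph{A weakly dependent reference measure.} Write $g_2(x-y)=\langle\Phi(x),\Phi(y)\rangle$ in a real Hilbert space, and let $S=\sum_i\Phi(x_i)$. Let $\eta$ minimize the convex coercive function
\[
\eta\mapsto\frac N2|\eta|^2+\log\int e^{-\langle\eta,S\rangle-\frac1N\sum_{i<j}g_1(x_{ij})}\,d\nu^{\otimes n}.
\]
Let $\tilde\P$ be the probability measure obtained by normalizing this integrand. Then $N\eta=\tilde\E S$. So the one-body potential
\[
\langle\eta,\Phi(x)\rangle=\frac1N\,\tilde\E\sum_ig_2(x-x_i)
\]
is nonnegative, and its $\nu$-integral is bounded independently of $\varepsilon$.

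Let $\partial_y$ denote the increment caused by adding a particle at $y$. This multiplies $e^{-W_Y}$ by $1-k(\cdot-y)$, where $0\le k\le\min(1,g/N)$. Since $\int e^{-W_Y}d\nu\asymp1$, we get
\[
|\partial_yG|\lesssim g*(|\varphi|\nu)(y)+\int|\varphi|\,d\nu\lesssim\varepsilon,\qquad
|\partial_y\partial_{y'}G|\lesssim\frac\varepsilon N\Big(1+\int g(x-y)g(x-y')\,d\nu(x)\Big).
\]
In particular, $\int|\partial_y\partial_{y'}G|\,d\nu(y)\lesssim\varepsilon/N$ for every $y'$.

Let $\tilde\P_t\propto e^{tG}\tilde\P$ with $|t|\le1$. Its one-particle conditional densities with respect to $\nu$ are $O(1)$. Removing another particle changes them by $O(\varepsilon/N)$ in $L^1(\nu)$. These constants do not depend on $\varepsilon$. Fix $\varepsilon$ so small that \eqref{dob} holds for all $\tilde\P_t$. By Young's convolution inequality,
\[
\Var_{\tilde\P_t}G\lesssim N\,\Big\|g*(|\varphi|\nu)+\int|\varphi|\,d\nu\Big\|^2_{L^2(\nu)}\lesssim\alpha^2 .
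\]
Integrating twice in $t$, the variable $G_0=G-\tilde\E G$ satisfies
\[
\log\tilde\E e^{G_0}\lesssim\alpha^2,\qquad\tilde\E G_0^2\lesssim\alpha^2 .
\]

\emph{Return to $\P'$.} The density $d\P'/d\tilde\P$ is proportional to $\exp(-|S-\tilde\E S|^2/2N)$. By \eqref{dob}, $\tilde\E|S-\tilde\E S|^2\le2Ng_2(0)$. Jensen's inequality then gives
\[
\P'\le e^{g_2(0)}\,\tilde\P .
\]
If $\alpha\le1$, then
\[
\log\E'e^{G_0}-\E'G_0\le\E'(e^{G_0}-1-G_0)\lesssim\tilde\E(e^{G_0}-1-G_0)\lesssim\alpha^2 .
\]
If $\alpha>1$, use $\log\E'e^{G_0}\lesssim1+\alpha^2$ and $|\E'G_0|\lesssim\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{AT}]
Normalize $\E f^2=1$ and let $\mathbb F=f^2\P$. Write $\mathsf H$ for unnormalized relative entropy. Condition on $x_1,\dots,x_{k-1}$, and let $\mathbb F'$ and $\P'$ be the resulting laws of $(x,Y)$, where $x=x_k$.

Let $a$ and $c$ be the densities of $x$ with respect to $\nu$ under $\mathbb F'$ and $\P'$. Put $\bar p=\E_{\mathbb F'}p_Y$, and note that $c=\E'p_Y$. Both $\bar p$ and $c$ are $O(1)$. All one-particle marginals of $\P'$ have bounded densities, so Jensen's inequality gives $c\gtrsim1$.

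By Lemma \ref{lap} and the entropy inequality, for $|\varphi|\le\varepsilon$,
\[
\int\varphi(\bar p-c)\,d\nu\le N^{-1}\mathsf H(\mathbb F'|\P')+C\|\varphi\|_{L^2(\nu)}^2 .
\]
Take $\varphi$ to be a small multiple of $\bar p-c$. This gives
\[
\|\bar p-c\|_{L^2(\nu)}^2\lesssim N^{-1}\mathsf H(\mathbb F'|\P').
\]
A second use of the entropy inequality yields
\[
\mathsf H(a|c)=\mathsf H(a|\bar p)+\int a\log\frac{\bar p}c\,d\nu\le2\mathsf H(a|\bar p)+\log\int\frac{\bar p^2}c\,d\nu\le2\mathsf H(a|\bar p)+\frac CN\mathsf H(\mathbb F'|\P').
\]
By joint convexity, $\mathsf H(a|\bar p)\le\E_{\mathbb F'}\mathsf H(\mathbb F'(\cdot|Y)\,|\,p_Y\nu)$.

Let $\mathsf H_k$ be the $\mathbb F$-expectation of $\mathsf H(\mathbb F'|\P')$. Then $\mathsf H_1=\Ent_\P(f^2)$ and $\mathsf H_{N+1}=0$. By the chain rule,
\[
\mathsf H_k-\mathsf H_{k+1}\le2\,\E\Ent_k(f^2)+\frac CN\mathsf H_k .
\]
For $N\ge2C$, iteration gives
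\[
\mathsf H_1\le2(1-C/N)^{-N}\sum_k\E\Ent_k(f^2)\le2e^{2C}\sum_k\E\Ent_k(f^2).\qedhere
\]
\end{proof}

\end{document}
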